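\documentclass[10pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fd}{\mathfrak d}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\into}{\hookrightarrow}
\newcommand{\upto}{\uparrow}
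\newcommand{\dto}{\downarrow}

\title[Blow-up criteria for NSE in endpoint Besov spaces]{Blow-up criteria for the Navier-Stokes equations in endpoint critical Besov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the critical norm blow-up criteria for the Navier-Stokes equations to the endpoint $p=\infty$ of the Besov scale. If a mild solution has a finite maximal time of existence $T^*$, then
\[
\lim_{\tau \dto 0} \frac1\tau \int_{T^*-\tau}^{T^*} \norm{u(\cdot,t)}_{\dot B^{-1}_{\infty,q}(\R^3)}^2 \, dt = \infty, \quad 1 \leq q < \infty.
\]
We also show that the norm tends to infinity in a family of Besov-Morrey spaces containing the non-endpoint critical Besov spaces. Both criteria come from a local theorem: a suitable weak solution whose vorticity vanishes in a ball at the final time is regular in that ball at that time. This theorem assumes neither spatial decay nor a scale-invariant bound.
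\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the behavior of critical norms at a singularity of the incompressible Navier-Stokes equations
\begin{equation}\tag{NSE}
\p_t u - \Delta u + u \cdot \nabla u + \nabla P = 0, \quad \div u = 0
\end{equation}
in three dimensions. A norm is critical if it is invariant under the symmetry
\begin{equation}\label{scaling}
u(x,t) \to r u(r x, r^2 t), \quad P(x,t) \to r^2 P(r x, r^2 t).
\end{equation}
With $s_p := -1+3/p$, the main examples form the chain
\begin{equation}\label{chain}
L^3 \into \dot B^{s_p}_{p,q} \into \dot B^{-1}_{\infty,q} \into \dot B^{-1}_{\infty,\infty}, \quad 3 < p,q < \infty.
\end{equation}

Suppose that a mild solution has maximal time of existence $T^* < \infty$. Escauriaza, Seregin, and {\v S}ver{\'a}k \cite{ESS} proved that its $L^3$ norm is unbounded as $t \upto T^*$, and Seregin \cite{SereginL3} proved that this norm tends to infinity. The first statement was extended to the second space in \eqref{chain} by Gallagher, Koch, and Planchon \cite{GKP}. Albritton \cite{Albritton} then obtained
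\begin{equation}\label{albritton}
\lim_{t \upto T^*} \norm{u(\cdot,t)}_{\dot B^{s_p}_{p,q}(\R^3)} = \infty, \quad 3 < p,q < \infty.
\end{equation}
Albritton and Barker \cite{ABBesov} allowed $q = \infty$, provided that the profile $u(\cdot,T^*)$ vanishes under rescaling about the singular point. Quantitative criteria were found by Tao \cite{TaoQuant} and Barker and Prange \cite{BarkerPrange} in $L^3$, and by Hu, Nguyen, Nguyen, and Zhang \cite{HNNZ} in a Besov setting.

All of these results require $p < \infty$, for a common reason. One zooms in on the singularity, obtains a solution that vanishes at the final time, and applies backward uniqueness near spatial infinity. The limit must therefore be regular outside a compact set, and this comes from the spatial decay that a finite $p$ provides. For $p=\infty$, regularity is known when the $\dot B^{-1}_{\infty,\infty}$ norm is small or has small jumps \cite{CheskidovShvydkoy,HmidiLi}. Seregin and Zhou \cite{SereginZhou} showed that a bound in this norm controls the scaled energies. The closest results to ours are due to Wang and Zhang \cite{WangZhang} and Li and Zhou \cite{LiZhou}. They treat large solutions bounded in $BMO^{-1}$ and $\dot B^{-1}_{\infty,\infty}$, respectively, whose final profile is a limit of test functions. They recover decay by assuming in addition that one component of the velocity is bounded in a critical space with $p<\infty$.

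We remove the need for decay. Below, a \emph{mild solution} is the maximal mild solution with divergence-free initial data in one of the spaces in \eqref{albritton}; see Theorem \ref{mild}. The Morrey spaces $\cM^p_l$ and the Besov-Morrey spaces $\dot \cN^{s}_{p,l,q}$ are recalled in the appendix. They satisfy
\begin{equation}\label{chain2}
\dot B^{s_p}_{p,q} = \dot \cN^{s_p}_{p,p,q} \into \dot \cN^{s_p}_{p,l,q} \into \dot B^{-1}_{\infty,q}, \quad 1 \leq l \leq p.
\end{equation}

\begin{thm}[Blow-up criteria]\label{main}
Let $u$ be a mild solution with $T^* < \infty$, and let $1 \leq q < \infty$. Then
\begin{equation}\label{meancrit}
\lim_{\tau \dto 0} \frac1\tau \int_{T^*-\tau}^{T^*} \norm{u(\cdot,t)}_{\dot B^{-1}_{\infty,q}(\R^3)}^2 \, dt = \infty.
\end{equation}
In particular, $\limsup_{t \upto T^*} \norm{u(\cdot,t)}_{\dot B^{-1}_{\infty,q}} = \infty$. Moreover,
\begin{equation}\label{limcrit}
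\lim_{t \upto T^*} \norm{u(\cdot,t)}_{\dot \cN^{s_p}_{p,l,q}(\R^3)} = \infty, \quad 3 < p < \infty, \quad \frac{2p}{3} < l \leq p.
\end{equation}
\end{thm}

The case $l=p$ of \eqref{limcrit} is \eqref{albritton}. When $l<p$, the space imposes no decay at infinity. For $q = \infty$, we have the following statement.

\begin{thm}[Blow-up profile]\label{profile}
Let $u$ be a mild solution with a singular point $(x_0,T^*)$, and let $r_n \dto 0$. Assume one of the following:
\begin{enumerate}[(a)]
\item $\sup_n r_n^{-2} \int_{T^*-r_n^2}^{T^*} \norm{u(\cdot,t)}_{\dot B^{-1}_{\infty,\infty}}^2 \, dt < \infty$;
\item $\sup_n \norm{u(\cdot,T^*-r_n^2)}_X < \infty$, where either $X = \cM^3_2$, or $X = \dot \cN^{s_p}_{p,l,\infty}$ with $p,l$ as in \eqref{limcrit}.
\end{enumerate}
Then $r_n u(x_0 + r_n \cdot,T^*)$ does not converge to zero in the sense of distributions.
\end{thm}

Case (b) with $l=p$ corresponds to the unforced criterion in \cite{ABBesov}. Case (a) removes the one-component hypothesis from the criteria of \cite{WangZhang,LiZhou} for mild solutions. For instance, a mild solution that is bounded in $BMO^{-1}$ cannot blow up with $u(\cdot,T^*) \in VMO^{-1}$.

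These criteria are consequences of a local theorem. Here and below, $\omega := \curl u$.

\begin{thm}[Singularities leave a trace]\label{trace}
Let $(u,P)$ be a suitable weak solution in $Q(1)$. If $\omega(\cdot,0) = 0$ in a neighborhood of $x_0 \in B(1)$, then $(x_0,0)$ is a regular point.
\end{thm}

Earlier arguments that rule out a singularity with vanishing trace use a scale-invariant bound or regularity near infinity; see \cite{ESS,SereginWeak}. Theorem \ref{trace} uses only the finiteness of the local energy. By compactness, it becomes an $\varepsilon$-regularity criterion in which smallness is required at one time only.

\begin{thm}[$\varepsilon$-regularity at the final time]\label{epsreg}
For every $M > 0$, there exist $\varepsilon, \varrho > 0$ with the following property. If $(u,P)$ is a suitable weak solution in $Q(1)$ and
\[
\iint_{Q(1)} |u|^3 + |P|^{3/2} \leq M, \quad \norm{\omega(\cdot,0)}_{H^{-2}(B(1/2))} \leq \varepsilon,
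\]
then $|u| \leq 1/\varrho$ in $Q(\varrho)$.
\end{thm}

\begin{cor}[Backward uniqueness without decay]\label{BU}
Let $(u,P)$ be a suitable weak solution in $B(R) \times (-T,0)$ for every $R$. Suppose that, for some functions $c_z(t)$,
\[
\sup_{z \in \R^3} \int_{-T}^0 \int_{B(z,1)} |u|^3 + |P - c_z(t)|^{3/2} \, dx \, dt < \infty.
\]
If $\omega(\cdot,0) \equiv 0$, then $\omega \equiv 0$.
\end{cor}

Two limitations should be pointed out. First, we do not prove that the $\dot B^{-1}_{\infty,q}$ norm tends to infinity pointwise in time. The proof of \eqref{limcrit} uses an energy estimate starting from a single time, and Palasek \cite{Palasek} has shown on the torus that \emph{a priori} estimates in terms of the $BMO^{-1}$ norm of the data are false. Second, the restriction $q<\infty$ cannot be removed if there is a blow-up with $|u| \leq C/(|x|+\sqrt{T^*-t})$, since such a solution is bounded in $L^{3,\infty}$. A discretely self-similar Type I blow-up has been announced by Alp{\"o}ge and Buckmaster, as reported in \cite{LeiRen}. We make no use of that announcement.

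We now describe the proof of Theorem \ref{trace}. Take a ball of regular points at time zero with a singular point on its boundary. A Carleman inequality shows that, at time $-s$, the vorticity at depth $h$ inside the ball is at most $e^{-ch/s}$. The exponent is linear in $h$, whereas a concentration of vorticity should have a Gaussian tail $e^{-Ch^2/s}$. The difficulty is to compare the two, because nothing is known about the size of the solution near the boundary of the ball.

For this purpose we track a \emph{front}, namely, the radius of the largest ball in which the vorticity is small in a weighted sense at a length scale $r$. The local energy inequality shows that the front moves inward with speed at most $C(r^{-1} + m(t))$, where $m$ is integrable in time. We take $r \sim s \log(1/s)$. Since $\int ds/(s\log(1/s))$ diverges, there are times at which the front is Lipschitz and the enstrophy is much smaller than $1/r$. Near such a time, the solution is regular in a space-time cone with its vertex on the front. A second Carleman inequality carries the exponential smallness to the vertex. It follows that the front could have been placed farther out, which is a contradiction.

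Several ingredients come from earlier work. A weighted vorticity estimate on a shrinking ball appears in Tao \cite{TaoLocal}. Removing the harmonic part of the velocity from the local energy inequality is an idea found in Wolf \cite{Wolf} and Kwon \cite{Kwon}. Carleman inequalities for the vorticity were introduced in \cite{ESS}, and our first weight resembles one used by Dard{\'e} and Ervedoza \cite{DardeErvedoza} in control theory. The splitting of the data follows Calder{\'o}n \cite{Calderon} and Albritton \cite{Albritton}.

The paper is organized as follows:
\begin{itemize}
\item Section \ref{sec:front} defines the front and bounds its speed (Proposition \ref{front}).
\item Section \ref{sec:carleman} contains the two Carleman arguments (Propositions \ref{ball} and \ref{cone}).
\item Section \ref{sec:apriori} derives local energy bounds from the hypotheses of Theorem \ref{profile}.
\item Section \ref{sec:proofs} proves the results stated above.
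\item Section \ref{sec:appendix} is an appendix with the notation and the known results that we use.
\end{itemize}

\section{The vorticity front}\label{sec:front}

Throughout this section, $(u,P)$ is a suitable weak solution in $B(5) \times (-1,0)$. Constants denoted by $C$ are absolute, and $C(u)$ may depend on the solution. The phrase ``$r$ is small'' also allows dependence on the solution. Define
\begin{equation}\label{mdef}
m(t) := \norm{u(\cdot,t)}_{L^6(B(4))}^2 + \norm{\nabla u(\cdot,t)}_{L^2(B(4))}^2 + \norm{P(\cdot,t)}_{L^3(B(4))}.
\end{equation}
In $B(5)$, the pressure is the sum of $R_iR_j(u_iu_j \mathbf 1_{B(5)})$ and a harmonic function. Hence
\[
\norm{P}_{L^3(B(4))} \leq C\norm{u}_{L^6(B(5))}^2 + C \norm{P}_{L^{3/2}(B(5))},
\]
and $m \in L^1(-1,0)$.

To work \emph{at scale $r$} means to apply \eqref{scaling} and keep the names $u,P,\omega,m$. Then $B(4)$ becomes $B(4/r)$, the function $m(t)$ becomes $r m(r^2t)$, and $\norm{u(\cdot,t)}_{L^2}^2 \leq C(u)/r$.

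\subsection{A local Biot-Savart law}

Fix a radial function $0 \leq \theta \in C^\infty_0(B(1))$ with integral one, and let $\theta_\ell := \ell^{-3}\theta(\cdot/\ell)$. Let $\Gamma := (4\pi|x|)^{-1}$ and $\Gamma_\ell := \Gamma - \theta_\ell * \Gamma$. Then $\Gamma_\ell$ vanishes outside $B(\ell)$, $|\nabla \Gamma_\ell| \leq C|x|^{-2}$, and $-\Delta (\Gamma_\ell * f) = f - \theta_\ell * f$. Set $\cB_\ell g := \curl (\Gamma_\ell * g)$. If $\div f = 0$, then
\begin{equation}\label{BS}
f - \theta_\ell * f = \cB_\ell \curl f, \qquad |\cB_\ell g(x)| \leq C \int_{B(\ell)} \frac{|g(x-y)|}{|y|^2} \, dy.
\end{equation}

We work at a small scale $r$. Write $\bar f := \theta * f$, and define
\begin{equation}
v := u - \bar u, \quad \sigma := \bar \omega, \quad \fe := |v|^2 + |\sigma|^2, \quad \fd := |\nabla v|^2 + |\nabla \sigma|^2.
\end{equation}
Thus $v = \cB_1 \omega$ and $\omega = \curl v + \sigma$. The density $\fe$ depends only on the nearby vorticity, but it has the regularity of the kinetic energy density. Our weight is
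\[
W(\rho) := e^{\rho/2} \text{ for } \rho \leq 0, \qquad W(\rho) := (1+\rho)^{1/2} \text{ for } \rho \geq 0.
\]
With $\la \rho \ra := 1 + \max(\rho,0)$, it satisfies
\begin{equation}\label{Wprop}
W' = \frac{W}{2\la \rho \ra}, \qquad W(\rho/\mu) \leq \mu^{-1/2} W(\rho) \quad (0 < \mu \leq 1).
\end{equation}
Both $W$ and $W'$ change by a bounded factor on intervals of bounded length.

Let $0 \leq \chi \leq 1$ be a cutoff equal to one on $B(3/r)$, supported in $B(7/(2r))$, and with $|\nabla \chi| \leq 1$. For $Y \leq 2/r$, we put $\rho = Y - |x|$ and define the following functions of $(t,Y)$:
\begin{gather*}
G := \int \chi W(\rho) \fe \, dx, \quad D := \int \chi W(\rho) \fd \, dx, \quad I := \int \chi W'(\rho) \fe \, dx, \\
\Omega := \int_{B(4/r)} W(\rho) |\omega|^2 \, dx.
\end{gather*}
The fields $v$ and $\sigma$ are convolutions of $\omega$ with integrable kernels supported in the unit ball, and $W \leq e^{-1/(2r)}$ outside $B(3/r)$. Therefore
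\begin{equation}\label{compare}
G \leq C \Omega, \qquad \Omega \leq C(G + D) + C e^{-1/(2r)} m.
\end{equation}

\begin{lem}[Velocity inside the front]\label{velocity}
Let $Y \leq 2/r$, $\rho := Y - |z| \geq 16$, and $\ell := \rho/4$. Then, for almost every time,
\begin{equation}\label{vel1}
\norm{u}_{L^6(B(z,2))}^2 \leq C \frac{m + G}{\rho} + C D,
\end{equation}
and, for $1 \leq \varrho \leq \ell$,
\begin{equation}\label{vel2}
\frac1\varrho \int_{B(z,\varrho)} |u|^2 \, dx \leq C \varrho \rho^{-1/2} G + C \varrho^2 \norm{\theta_\ell * u}_{L^\infty(B(z,\ell))}^2.
\end{equation}
\end{lem}

\begin{proof}
On $B(z,2\ell)$, we have $\chi = 1$, and the weight is comparable to $\rho^{1/2}$. By \eqref{BS},
\[
u = \theta_\ell * u + u_1 + u_2, \quad u_1 := \cB_\ell \curl v = v - \theta_\ell * v, \quad u_2 := \cB_\ell \sigma.
\]
Young's inequality and the Hardy-Littlewood-Sobolev inequality give
\[
\norm{u_1}_{L^2(B(z,\ell))}^2 + \norm{u_2}_{L^6(B(z,\ell))}^2 \leq C\rho^{-1/2} G, \quad \norm{u_1}_{L^6(B(z,\ell))}^2 \leq C \rho^{-1/2} D.
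\]
The first bound and H{\"o}lder's inequality prove \eqref{vel2}.

For $x \in B(z,2)$, split the integral in \eqref{BS} for $u_2$ at $|y| = a := \rho^{1/2} \leq \ell$. By the H{\"o}lder and Sobolev inequalities,
\begin{align*}
|u_2(x)|^2 &\leq C a \norm{\sigma}_{L^6(B(x,a))}^2 + C a^{-1} \norm{\sigma}_{L^2(B(x,\ell))}^2 \\
&\leq C a \norm{\nabla \sigma}_{L^2(B(x,\ell))}^2 + C a^{-1} \norm{\sigma}_{L^2(B(x,\ell))}^2 \leq C D + C G/\rho.
\end{align*}
Since $|\theta_\ell * u|^2 \leq C m/\ell$, we obtain \eqref{vel1}.
\end{proof}

\subsection{A monotone quantity}

To absorb the errors caused by $\chi$, we set
\[
\cG(t,Y) := G(t,Y) + \cE(t), \qquad \cE(t) := e^{-1/(4r)} \int_t^0 (1+m) \, dt'.
\]
Note that $\cE \to 0$ uniformly as $r \dto 0$. A time is \emph{admissible} if it is a Lebesgue point of $t \mapsto \chi \fe(\cdot,t) \in L^1$. Only countably many scales will occur, so almost every time is admissible for all of them.

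\begin{lem}[Monotonicity]\label{monotone}
There are absolute constants $\delta \in (0,1/2]$ and $C_1 \geq 1$ such that the following holds for small $r$. Let $t_1 < t_2$ be admissible, let $Y_1 \leq 2/r$, and set $\tilde Y(t) := Y_1 - C_1 \int_{t_1}^t (1+m)$. If $\cG(t_1,Y_1) \leq \delta$, then
\begin{equation}\label{monotoneeq}
\cG(t_2,\tilde Y(t_2)) + \frac12 \int_{t_1}^{t_2} D(t,\tilde Y(t)) \, dt \leq \delta.
\end{equation}
\end{lem}

\begin{proof}
1. \textit{Local energy inequality for $\fe$}. Let $F := \omega \times u$ and $\Pi := P + |u|^2/2$. The equations and the local energy inequality take the form
\[
\p_t u - \Delta u + F + \nabla \Pi = 0, \qquad (\p_t - \Delta)|u|^2 + 2|\nabla u|^2 \leq -2 \div (\Pi u).
\]
The field $\bar u$ solves the mollified equation. It is smooth in space, and $\p_t \bar u \in L^{3/2}_t C^k_x$ for every $k$. Thus we may use it as a multiplier, which gives
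\begin{align*}
(\p_t - \Delta)(u \cdot \bar u) + 2 \nabla u : \nabla \bar u &= - F \cdot \bar u - \bar F \cdot u - \div (\Pi \bar u + \bar \Pi u), \\
(\p_t - \Delta)|\bar u|^2 + 2|\nabla \bar u|^2 &= -2 \bar F \cdot \bar u - 2 \div (\bar \Pi \bar u).
\end{align*}
Let $\Pi^\sharp := \Pi - \bar \Pi$. Since $-\Delta \Pi = \div F$, we have $\Pi^\sharp = \div (\Gamma_1 * F)$. Expanding $|v|^2 = |u - \bar u|^2$ and using $F \cdot \bar u = (\omega \times v) \cdot \bar u$, we find
\[
(\p_t - \Delta)|v|^2 + 2|\nabla v|^2 \leq -2 \div (\Pi^\sharp v) + 2 (\omega \times v) \cdot \bar u + 2 \bar F \cdot v.
\]
Also, $(\p_t - \Delta)|\sigma|^2 + 2|\nabla \sigma|^2 = -2 \sigma \cdot \curl \bar F$. Write $F = F_1 + F_2$, where $F_1 := \curl v \times u$ and $F_2 := \sigma \times u$. Adding the two relations, we obtain
\begin{equation}\label{LEIe}
\p_t \fe + 2 \fd \leq \div J + \cR
\end{equation}
in the sense of distributions, with
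\begin{align*}
J &:= \nabla \fe - 2 \Pi^\sharp v - 2 \bar F_2 \times \sigma, \\
\cR &:= 2 (\omega \times v) \cdot \bar u + 2 \bar F \cdot v - 2 \sigma \cdot \curl \bar F_1 - 2 \bar F_2 \cdot \curl \sigma.
\end{align*}

2. \textit{Estimates on unit balls}. Let
\[
\fe_z := \int_{B(z,2)} \fe, \quad \fd_z := \int_{B(z,2)} \fd, \quad U_z := \norm{u}_{L^6(B(z,2))}.
\]
Then $\norm{F_1}_{L^{3/2}(B(z,2))} \leq C U_z \fd_z^{1/2}$ and $\norm{F_2}_{L^{3/2}(B(z,2))} \leq C U_z \fe_z^{1/2}$. The same bounds hold for $\bar F_1$ and $\bar F_2$, respectively, in $C^1(B(z,1))$. In the next display, all norms are taken over $B(z,1)$:
\begin{gather*}
\norm{\bar u}_{L^\infty} \leq C U_z, \quad \norm{\omega}_{L^2} \leq C (\fe_z + \fd_z)^{1/2}, \\
\norm{\Pi^\sharp}_{L^2} \leq C U_z (\fe_z + \fd_z)^{1/2}, \quad \norm{v}_{L^2} \leq C \min(\fe_z,\fd_z)^{1/2}.
\end{gather*}
The third bound uses $\nabla \Gamma_1 \in L^{6/5}$. The fourth uses $v = \cB_1 \curl v + \Gamma_1 * \curl \sigma$. Consequently,
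\begin{equation}\label{RJ}
\begin{aligned}
\int_{B(z,1)} |\cR| &\leq C U_z (\fe_z \fd_z)^{1/2}, \\
\int_{B(z,1)} |J| &\leq C (1+U_z)(\fe_z \fd_z)^{1/2} + C U_z \fe_z.
\end{aligned}
\end{equation}

3. \textit{Summation}. We test \eqref{LEIe} with $\chi W(\tilde Y(t) - |x|)$ between $t_1$ and $t_2$. This function is Lipschitz in space and $W^{1,1}$ in time. It is allowed, by approximation, because $\fe \in L^\infty_t L^1_x$ and $\fd, J, \cR \in L^1$. The time derivative of the weight contributes $-C_1(1+m)I$. The remaining terms on the right are at most
\[
\int \chi W |\cR| + \chi W' |J| + |\nabla \chi| W |J| \, dx.
\]
We write this integral as an average of integrals over the balls $B(z,1)$ and apply \eqref{RJ}.

If $|z| \geq 3/r - 2$, then $W \leq C e^{-1/(2r)}$, $\fe_z \leq C(u)/r$, and $\fd_z + U_z^2 \leq Cm$. These centers contribute at most $e^{-1/(4r)}(1+m) = -\cE'$ when $r$ is small.

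For the other centers, $\chi = 1$ on $B(z,2)$. Put $\rho = \tilde Y - |z|$. By \eqref{Wprop} and Young's inequality, they contribute at most
\[
D + C \int_{|z| < 3/r-2} W(\rho) \big( U_z^2 + \la \rho \ra^{-2} \big) \fe_z \, dz.
\]
We have $U_z^2 \leq C(m+G)/\la \rho \ra + CD$. This is \eqref{vel1} if $\rho \geq 16$, and it follows from $U_z^2 \leq m$ otherwise. Hence there is an absolute constant $C' \geq 1$ such that $\cG(t_2,\tilde Y(t_2)) \leq \Xi(t_2)$, where
\[
\Xi(t) := \cG(t_1,Y_1) + \int_{t_1}^t \big[ C'(1+m+G) - C_1(1+m) \big] I + (C'G - 1) D \, dt'.
\]

4. \textit{Continuity argument}. Take $C_1 := 2C'$ and $\delta := 1/(4C')$. The function $\Xi$ is absolutely continuous, and $G \leq \Xi$ almost everywhere. As long as $\Xi \leq 2\delta$, we therefore have $\Xi' \leq -D/2$. Since $\Xi(t_1) \leq \delta$, this remains true at all later times, and \eqref{monotoneeq} follows.
\end{proof}

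\subsection{Motion of the front}

The function $\cG(t,\cdot)$ is continuous and non-decreasing, and it tends to $\cE(t) < \delta$ as $Y \to -\infty$. We define the \emph{front} at scale $r$ by
\begin{equation}\label{frontdef}
Y(t) := \max \{ Y \leq 2/r : \cG(t,Y) \leq \delta \}.
\end{equation}
In the original variables, its radius is $R_r(t) := r Y(t/r^2) \leq 2$. The next proposition is stated in the original variables.

\begin{prop}[Motion of the front]\label{front}
There is an absolute constant $\lambda \in (0,1/20]$ such that the following hold for small $r$ and admissible times $t_1 < t_2$.
\begin{enumerate}[(i)]
\item $R_r(t_2) \geq R_r(t_1) - C_1 \int_{t_1}^{t_2} (r^{-1} + m) \, dt$.
\item If $r' \leq 2\lambda r$ and $t_2 - t_1 \geq r^2$, then
\[
R_{r'}(t_2) \geq R_r(t_1) - C_1 \int_{t_1}^{t_2} \big( (r')^{-1} + m \big) \, dt.
\]
\item Let $\eta > 0$, and let $r$ be small depending also on $\eta$. If $t_1 \leq -r^2$ and
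\[
R_r(t_1) - C_1 \int_{t_1}^0 (r^{-1} + m) \, dt \geq |x| + \eta,
\]
then $(x,0)$ is a regular point.
\item If $\omega$ is bounded in $B(R) \times (-T,0)$, where $R \leq 2$, then $R_r \geq R - o(1)$ as $r \dto 0$, uniformly on $(-T,0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) is Lemma \ref{monotone}.

For (ii), combine \eqref{monotoneeq} with \eqref{compare} on a time interval of unit length at scale $r$. This gives an admissible $t' \in (t_1,t_1+r^2)$ such that
\[
r \int_{B(4)} W\Big( \frac{R' - |x|}{r} \Big) |\omega(x,t')|^2 \, dx \leq C\delta, \quad R' := R_r(t_1) - C_1 \int_{t_1}^{t'} (r^{-1}+m) \, dt.
\]
The left-hand side is $\Omega$ in the original variables. By \eqref{Wprop}, the same expression with $r'$ in place of $r$ is at most $C (r'/r)^{1/2} \delta$. By \eqref{compare}, if $\lambda$ is sufficiently small, the corresponding value of $G$ at scale $r'$ is at most $\delta/2$. Thus $R_{r'}(t') \geq R'$. Now apply (i) at scale $r'$.

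For (iii), work at scale $r$ and let $z := x/r$. By (i), we have $G(t,|z|+\eta/r) \leq \delta$ for almost every $t \in (-1,0)$. Apply \eqref{vel2} with $\rho = \eta/r$ and $\varrho = 1$, and use $|\theta_\ell * u|^2 \leq C\ell^{-3}\norm{u}_{L^2}^2$. This gives
\[
\int_{B(z,1)} |u(y,t)|^2 \, dy \leq C (r/\eta)^{1/2} + C(u) r^2 \eta^{-3}.
\]
For small $r$, Theorem \ref{chaewolf} applies.

For (iv), fix $\eta>0$ and work at scale $r$. We have $\fe \leq C(u) r^4$ in $B(R/r-1)$, and $\int \chi \fe \leq C(u)/r$. Hence
\[
G(t,(R-\eta)/r) \leq C(u) \big( r^{1/2} + r^{-1} e^{-\eta/(2r)} \big),
\]
which tends to zero.
\end{proof}

\section{Carleman estimates}\label{sec:carleman}

Both estimates begin with the same standard computation. Let $f$ be a compactly supported vector field with $f, \p_t f, \nabla^2 f \in L^2(\R^{3+1})$. Let $\Phi$ be smooth near its support, and put $w := e^\Phi f$. Then $e^\Phi(\p_t - \Delta) f = Aw - Sw$, where
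\[
A := \p_t + 2 \nabla \Phi \cdot \nabla + \Delta \Phi, \quad S := \Delta + V, \quad V := |\nabla \Phi|^2 + \p_t \Phi.
\]
Expand the square, integrate by parts in the cross term, and discard $|Aw|^2$. The result is
\begin{equation}\label{carl1}
\iint e^{2\Phi} |(\p_t - \Delta) f|^2 \geq \iint |Sw|^2 + 4 \nabla^2\Phi(\nabla w,\nabla w) + \Theta |w|^2,
\end{equation}
where
\begin{equation}\label{Theta}
\begin{aligned}
\Theta &:= \p_t V + 2 \nabla \Phi \cdot \nabla V - \Delta^2 \Phi \\
&= \p_t^2 \Phi + 4 \nabla \Phi \cdot \nabla \p_t \Phi + 4 \nabla^2 \Phi(\nabla \Phi,\nabla \Phi) - \Delta^2 \Phi.
\end{aligned}
\end{equation}
Our weights are not convex. To control the gradient, we use the identity
\begin{equation}\label{carl2}
\iint a |\nabla w|^2 = \iint \big( aV + \tfrac12 \Delta a \big) |w|^2 - a w \cdot Sw,
\end{equation}
which holds for every smooth function $a$.

\subsection{Decay in a ball of regular points}

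\begin{prop}[Decay in a ball]\label{ball}
Let $(u,P)$ be a suitable weak solution in $B(5) \times (-1,0)$. Suppose that $(x,0)$ is regular for all $x \in B(1)$ and that $\omega(\cdot,0) = 0$ in $B(1)$. Then, for each $R \in [1/2,1)$, there exists $T>0$ such that
\begin{equation}\label{balleq}
\int_{-T}^0 \int_{B(R)} \exp\Big( \frac{R^2-|x|^2}{4|t|} \Big) \big( |\omega|^2 + |\nabla \omega|^2 \big) \, dx \, dt < \infty.
\end{equation}
\end{prop}

\begin{proof}
1. \textit{The inequality}. Let $0 < \eta \leq T \leq 1/100$, and set
\[
g(t) := \frac{1}{\eta - t}, \quad \Phi := \frac{g(t)}{8} (R^2 - |x|^2).
\]
Suppose that $f$ is supported in $B(1) \times [-2T,0]$, where $g \geq 1/(3T) \geq 32$. We compute
\[
V = g^2 \Big( \frac{R^2}{8} - \frac{|x|^2}{16} \Big), \quad 4\nabla^2 \Phi = -g \, \mathrm{Id}, \quad \Theta = 2gV + \frac{g^3|x|^2}{16}.
\]
In particular, $\Theta - gV = R^2g^3/8$. By \eqref{carl2} with $a = g$, the right-hand side of \eqref{carl1} equals
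\[
\iint |Sw|^2 + g w \cdot Sw + \frac{R^2}{8} g^3 |w|^2 \geq \iint \frac12 |Sw|^2 + \frac{1}{64} g^3 |w|^2.
\]
Using \eqref{carl2} once more, together with $|\nabla \Phi| \leq g$, we obtain
\begin{equation}\label{carlball}
\iint e^{2\Phi} \big( g |\nabla f|^2 + g^3 |f|^2 \big) \leq C \iint e^{2\Phi} |(\p_t - \Delta) f|^2.
\end{equation}

2. \textit{Cutoff}. Fix $R < R' < 1$. By compactness and Theorem \ref{serrin}, the spatial derivatives of $u$ are bounded in $B(R') \times (-2T,0)$ when $T$ is small. The vorticity equation then shows that $\p_t \omega$ is bounded and that
\[
|(\p_t - \Delta)\omega| \leq C(u,R) (|\omega| + |\nabla \omega|).
\]
Let $f := \zeta(x) \psi(t) \omega$. Here $\zeta \in C^\infty_0(B(R'))$ equals one on $B(R)$, and $\psi$ equals one for $t \geq -T$ and zero for $t \leq -2T$. Since $\omega(\cdot,0) = 0$, we may extend $f$ by zero to $t>0$ and apply \eqref{carlball}.

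If $T$ is small, the terms containing $f$ and $\nabla f$ on the right are absorbed by the left-hand side. The remaining terms contain a derivative of $\zeta$ or $\psi$. On their support, $\Phi \leq 1/(8T)$, so they are bounded independently of $\eta$. Let $\eta \dto 0$ and use Fatou's lemma.
\end{proof}

\subsection{Propagation to the vertex of a cone}

The next result plays the role of a Hopf lemma. The coefficients and the shape of the cone each cost a bounded amount of exponential decay rate per dyadic distance from the vertex. This is why the rate $b$ must exceed a multiple of $\log L$.

\begin{prop}[Decay in a cone]\label{cone}
For every $C_0 \geq 1$, there exist $K, \rho_0, L_0 \geq 1$ and $\kappa \in (0,1)$ with the following property. Let $L \geq L_0$, $\tau \geq 1$, and
\begin{equation}\label{param}
K \log L \leq b \leq H^{1/2}, \qquad H \leq \kappa \min(L, b\tau).
\end{equation}
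Write $\rho := L - |x|$ and
\[
\cC := \{ (x,t) : |t| < \tau, \ C_0(1+|t|) < \rho < H \}.
\]
Suppose that $\p_t \omega$ and $\nabla^2 \omega$ are locally bounded in $\cC$, and that
\begin{gather}
|\omega| + |\nabla \omega| \leq C_0, \quad |(\p_t - \Delta) \omega|^2 \leq C_0 \Big( \frac1\rho + \frac1\tau \Big) \big( |\omega|^2 + |\nabla \omega|^2 \big) \quad \text{in } \cC, \label{conehyp1} \\
\iint_{\cC \cap \{ \rho \geq H/2 \}} |\omega|^2 + |\nabla \omega|^2 \leq e^{-6bH}. \label{conehyp2}
\end{gather}
Then
\begin{equation}\label{coneconcl}
\int_{-1}^1 \int_{\rho_0 < \rho < H/2} |\omega|^2 \, dx \, dt \leq \frac1L.
\end{equation}
\end{prop}

\begin{proof}
1. \textit{The weight}. Let $k := 6C_0$. We require $K \geq 25k$ and $\kappa \leq 1/1280$, and we take $L_0$ large, so that $b$ is large and $b \geq K$. With $y := bt$ and $N := (\rho^2+y^2)^{1/2}$, define, for $1 \leq \rho \leq H$,
\[
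\Phi := b\rho + \frac bH (\rho^2 - y^2) + K \rho \log \rho - k(N+b), \qquad a := \frac bH + \frac K\rho.
\]
Since $K \log \rho \leq b$,
\begin{equation}\label{Phiupper}
\Phi \leq 3b\rho - \frac bH y^2 - kb(1+|t|).
\end{equation}
On the compact set $\Sigma := \{ 1 \leq \rho \leq H, \ \Phi \geq 0 \}$, we therefore have $\rho \geq 2C_0(1+|t|)$ and $|y| \leq 2H$. In particular, $|t| \leq 2\kappa\tau$, so $\Sigma \cap \{ \rho < H \} \subset \cC$. Also, $|x| \geq L/2$ on $\Sigma$.

The second derivatives of $N$ in $(\rho,y)$ are bounded by $1/\rho$. Thus, on $\Sigma$,
\begin{gather*}
b \leq \Phi_\rho \leq 5b, \quad |\Phi_y| \leq 5b, \quad V \leq 30b^2, \\
\Phi_{\rho\rho} \geq \frac{2b}{H} + \frac{K-k}{\rho}, \quad \Phi_{yy} \geq -\frac{2b}{H} - \frac k\rho, \quad |\Phi_{\rho y}| \leq \frac k\rho.
\end{gather*}
Moreover, $\Delta^2 \Phi = \Phi_{\rho\rho\rho\rho} - 4|x|^{-1}\Phi_{\rho\rho\rho}$ is bounded in absolute value by $Ca$. By \eqref{Theta},
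\begin{align*}
\Theta &= b^2 \Phi_{yy} + 4b \Phi_\rho \Phi_{\rho y} + 4 \Phi_\rho^2 \Phi_{\rho\rho} - \Delta^2 \Phi \\
&\geq b^2 \Big( \frac{6b}{H} + \frac{4K - 25k}{\rho} \Big) - Ca \geq 2b^2 a.
\end{align*}
The eigenvalues of the spatial Hessian $\nabla^2 \Phi$ are $\Phi_{\rho\rho} \geq 0$ and $-\Phi_\rho/|x| \geq -10\kappa a$.

2. \textit{The inequality}. Let $f$ be supported in $\Sigma$. Since $a \leq 2b$ and $\Delta a \leq 4a$, the identity \eqref{carl2} gives
\[
\iint a |\nabla w|^2 \leq \iint |Sw|^2 + 32 b^2 a |w|^2.
\]
Hence the right-hand side of \eqref{carl1} is at least
\[
\iint |Sw|^2 + 2b^2 a |w|^2 - 40 \kappa a |\nabla w|^2 \geq \iint \frac12 |Sw|^2 + b^2 a |w|^2.
\]
Combining the last two displays with $|\nabla \Phi| \leq 5b$, we obtain
\begin{equation}\label{carlcone}
\iint a e^{2\Phi} \big( |\nabla f|^2 + b^2 |f|^2 \big) \leq C \iint e^{2\Phi} |(\p_t - \Delta) f|^2.
\end{equation}
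The constant is absolute. In particular, it does not depend on $K$ or $\kappa$.

3. \textit{Cutoff}. Let $\zeta := \zeta_1(\Phi) \zeta_2(\rho/H)$, where $\zeta_1,\zeta_2$ are smooth with values in $[0,1]$, and
\begin{gather*}
\zeta_1 = 0 \text{ on } (-\infty,0], \quad \zeta_1 = 1 \text{ on } [1,\infty), \\
\zeta_2 = 1 \text{ on } (-\infty,1/2], \quad \zeta_2 = 0 \text{ on } [3/4,\infty).
\end{gather*}
Extended by zero, $\zeta$ is compactly supported in $\cC \cap \Sigma$. It satisfies $|\nabla \zeta|^2 + |\p_t \zeta| + |\Delta \zeta| \leq Cb^2$. Let $f := \zeta \omega$. By \eqref{param}, we have $1/\rho + 1/\tau \leq \max(1/K,\kappa) a$. Hence \eqref{conehyp1} gives
\[
|(\p_t - \Delta) f|^2 \leq C C_0 \max(1/K,\kappa) \, a \big( |f|^2 + |\nabla f|^2 \big) + C C_0 b^4 \big( |\omega|^2 + |\nabla \omega|^2 \big) \mathbf 1_E,
\]
where $E := \Sigma \cap (\{ \Phi \leq 1 \} \cup \{ H/2 \leq \rho \leq 3H/4 \})$.

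We now fix $K$ large and $\kappa$ small, depending on $C_0$, so that the first term is absorbed in \eqref{carlcone}. For the second term, use $|\Sigma| \leq CL^4$ where $\Phi \leq 1$. Where $\rho \geq H/2$, use $\Phi \leq 3bH$ and \eqref{conehyp2}. Since $a \geq b/H$, we conclude that
\[
\iint e^{2\Phi} |f|^2 \leq C C_0^3 H b L^4 \leq C C_0^3 L^6.
\]

Finally, let $\rho_0 := 4k+4$. If $|t| \leq 1$ and $\rho_0 < \rho < H/2$, then
\[
\Phi \geq b\rho - b^3/H - k(\rho + 2b) \geq b(\rho/2 - 1 - 2k) \geq b.
\]
At such points, $f = \omega$ and $e^{2\Phi} \geq L^{2K}$. This proves \eqref{coneconcl} if $L_0$ is large.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

In this section, $u$ is a mild solution, and $X$ is one of the spaces in Theorem \ref{profile}(b). Constants may depend on $X$. We call a vector field \emph{nice} if it is divergence free, belongs to $L^{p_0}$ for some $3<p_0<\infty$, and is bounded together with all its derivatives. Each $u(\cdot,t)$ with $0 < t < T^*$ is nice.

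\subsection{Splitting of the data}

We adapt the splitting in \cite[Lemma 2.2]{Albritton} to uniformly local spaces.

\begin{lem}[Splitting]\label{split}
There exists $\gamma \in (0,1)$ with the following property. Every nice $f$ with $\norm{f}_X \leq M$ is a sum $U_0 + V_0$ of nice fields such that
\[
\norm{U_0}_{L^2_{\rm uloc}} \leq C(M), \qquad \norm{e^{t\Delta} V_0}_{L^\infty} \leq C(M) t^{-(1-\gamma)/2} \quad (0 < t \leq 1).
\]
\end{lem}

\begin{proof}
If $X = \cM^3_2$, take $V_0 = 0$. Otherwise, $l > 2$ and $3l/p > 2$, so we may choose $\gamma$ with
\[
\alpha := 3l/p - 2 - \gamma(l-2) > 0.
\]
For $j \geq 0$, let $g_j$ be the restriction of $\dot \Delta_j f$ to the set where $|\dot \Delta_j f| > 2^{j(1-\gamma)}$. Since $f$ is bounded, only finitely many $g_j$ are non-zero. For every $z$,
\[
\int_{B(z,1)} |g_j|^2 \leq 2^{-j(1-\gamma)(l-2)} \int_{B(z,1)} |\dot \Delta_j f|^l \leq M^l 2^{-\alpha j}.
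\]
Set $U_0 := \sum_{j \geq 0} \bP \tilde \Delta_j g_j$. The kernels of $\bP \tilde \Delta_j$ are bounded in $L^1$, which proves the first estimate. The remainder is
\[
V_0 = \dot S_0 f + \sum_{j \geq 0} \bP \tilde \Delta_j (\dot \Delta_j f - g_j).
\]
By \eqref{chain2}, $\norm{\dot S_0 f}_{L^\infty} \leq CM$. The heat flow of the $j$th term is bounded by $C 2^{j(1-\gamma)} e^{-ct4^j}$. Summing in $j$ proves the second estimate.
\end{proof}

\subsection{Local energy bounds}

Let $\phi(x) := (1+|x|^2)^{-2}$.

\begin{prop}[Energy bound]\label{energy}
Let $u$ be a mild solution, translated and rescaled so that $T^* = 0$ and the initial time is less than $-1$. Suppose that either
\[
\text{\rm (a) } \int_{-1}^0 \norm{u(\cdot,t)}_{\dot B^{-1}_{\infty,\infty}}^2 \, dt \leq M, \qquad \text{or} \qquad \text{\rm (b) } \norm{u(\cdot,-1)}_X \leq M.
\]
Then
\begin{equation}\label{energyeq}
\sup_{-1/2 < t < 0} \int \phi |u|^2 \, dx + \int_{-1/2}^0 \int \phi |\nabla u|^2 \, dx \, dt \leq C(M).
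\end{equation}
\end{prop}

\begin{proof}
1. \textit{Case (a)}. Define
\[
\beta := \norm{u}_{\dot B^{-1}_{\infty,\infty}}, \quad E := \int \phi |u|^2, \quad D := \int \phi |\nabla u|^2, \quad A := \Big( \int \phi |u|^4 \Big)^{1/2}.
\]
Let $\omega^*$ be the maximal function of $\omega$ over balls of radius at most one. By \eqref{BS} and \eqref{testfn}, we have $|u| \leq C\beta/\ell + C\ell \omega^*$ for all $0 < \ell \leq 1$. Optimizing in $\ell$ gives $|u|^2 \leq C(\beta \omega^* + \beta^2)$. The local maximal operator is bounded on $L^2(\phi \, dx)$, and $\phi$ is integrable. Therefore
\begin{equation}\label{refined}
E \leq C A \leq C (\beta D^{1/2} + \beta^2).
\end{equation}
This is a local form of the refined Sobolev inequality of \cite{GMO}.

Since $|\nabla \phi| + |\Delta \phi| \leq C\phi$, the energy identity and the pressure estimate \eqref{pressure2} give
\[
E' + 2D \leq CE + C A E^{1/2}.
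\]
Put $y := 1+E$ and $h := 1+\beta^2$. By \eqref{refined} and Young's inequality,
\begin{equation}\label{riccati}
y' + D \leq C h y, \qquad D \geq c y^2/h - h.
\end{equation}
As $y \geq 1$, it follows that $(1/y)' \geq c/h - Ch/y$. We integrate from $-1$ and use the Cauchy-Schwarz inequality:
\[
\frac{1}{y(t)} \geq c e^{-C(1+M)} \int_{-1}^t \frac{dt'}{h} \geq c e^{-C(1+M)} \frac{(1+t)^2}{1+M}.
\]
This bounds $y$ on $[-1/2,0)$. The first inequality in \eqref{riccati} then bounds $\int_{-1/2}^0 D \, dt$.

2. \textit{Case (b)}. Translate and rescale so that $[-1,0)$ becomes $[0,T)$, where $T = T(M) \leq 1$ will be chosen below. The norm in $X$ changes by a bounded factor that is independent of $T$. Split $u(\cdot,0) = U_0 + V_0$ as in Lemma \ref{split}.

The kernel of $e^{t\Delta} \bP \div$ has $L^1$ norm $Ct^{-1/2}$. Thus the contraction principle in the norm $\sup_t t^{(1-\gamma)/2}\norm{V}_{L^\infty}$ gives a mild solution $V$ with data $V_0$ on $[0,T]$, for $T$ small depending on $M$. By the usual smoothing estimate,
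\begin{equation}\label{Vbound}
\norm{V(\cdot,t)}_{L^\infty} + t^{1/2} \norm{\nabla V(\cdot,t)}_{L^\infty} \leq C(M) t^{-(1-\gamma)/2}.
\end{equation}
Since $V_0$ is nice, $V$ and its derivatives are bounded up to $t=0$. The difference $U := u - V$ solves
\begin{gather*}
\p_t U - \Delta U + (U+V) \cdot \nabla U + U \cdot \nabla V + \nabla (P_1 + P_2) = 0, \\
P_1 := R_iR_j(U_iU_j), \quad P_2 := 2R_iR_j(U_iV_j).
\end{gather*}
We estimate it in uniformly local spaces, as in \cite{Lemarie}. The function
\[
y(t) := \sup_z \Big( \sup_{0 \leq t' \leq t} \int_{B(z,1)} |U(x,t')|^2 \, dx + \int_0^t \int_{B(z,1)} |\nabla U|^2 \, dx \, dt' \Big)
\]
is finite and continuous on $[0,T)$. Multiply the equation by $U$ times a cutoff that equals one on $B(z,1)$ and is supported in $B(z,2)$, and integrate by parts in the term $U \cdot \nabla V$. By interpolation, \eqref{pressure1}, and \eqref{Vbound}, there are functions $c_1(t), c_2(t)$ such that
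\begin{align*}
\int_0^t \int_{B(z,2)} |U|^3 + |P_1 - c_1| |U| &\leq C t^{1/4} y(t)^{3/2}, \\
\int_0^t \int_{B(z,2)} |U|^2 + |V||U|(|U| + |\nabla U|) + |P_2 - c_2||U| &\leq C(M) t^{\gamma/2} y(t).
\end{align*}
Therefore
\[
y(t) \leq C(M) + C(M) t^{\gamma/2} y(t) + C t^{1/4} y(t)^{3/2}.
\]
By continuity, $y \leq C(M)$ on $[0,T)$ if $T(M)$ is small. Together with \eqref{Vbound}, this bounds the uniformly local energy of $u$ on $(T/2,T)$. Undoing the rescaling gives \eqref{energyeq}.
\end{proof}

\section{Proof of main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{trace}]
Suppose that $(x_0,0)$ is singular. The regular points at time zero form an open set, which is dense by Theorem \ref{ckn}. Choose a regular point very close to $x_0$, and consider the singular point nearest to it. After translating and rescaling, we are in the following situation:
\begin{itemize}
\item $(u,P)$ is a suitable weak solution in $B(5) \times (-1,0)$;
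\item $\omega(\cdot,0) = 0$ in $B(1)$, and $(x,0)$ is regular for every $x \in B(1)$;
\item $(x_1,0)$ is singular for some $x_1$ with $|x_1| = 1$.
\end{itemize}
We use the notation of Section \ref{sec:front}. Two absolute constants, $\Lambda \geq 2$ and $\varepsilon \in (0,1)$, will be fixed in Steps 4 and 5. The constants $C$, $C_0$, and $C_2$ below do not depend on them. The index $j$ is always taken sufficiently large.

1. \textit{Location of the front}. Let
\[
s_j := \lambda^j, \quad r_j := \Lambda j s_j, \quad R_j := R_{r_j}.
\]
Then $r_j^2/s_j \to 0$, $s_j/r_j \to 0$, and $\int_{-s_j}^0 m \to 0$. We claim that
\begin{equation}\label{Rtoone}
R_j(t) \to 1 \quad \text{uniformly for admissible } t \in (-s_j,-s_j/10).
\end{equation}
The lower bound follows from Proposition \ref{front}(iv), since $\omega$ is bounded near time zero on each ball $B(R)$ with $R<1$. The upper bound follows from Proposition \ref{front}(iii), since $(x_1,0)$ is singular.

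2. \textit{Choice of a good time}. Choose admissible times
\[
t_j \in (-s_j, -9s_j/10), \quad t_j' \in (-s_j/5, -s_j/10).
\]
By Proposition \ref{front}(i), the function
\[
Z_j(t) := R_j(t) + C_1 \int_{t_j}^t (r_j^{-1} + m) \, dt'
\]
is non-decreasing on the admissible times. We extend it monotonically to $[t_j,t_j']$. Since $r_{j+1} \leq 2\lambda r_j$ and $t_{j+1} - t_j' \geq s_j/20 \geq r_j^2$, Proposition \ref{front}(ii) gives
\[
Z_j(t_j') - Z_j(t_j) \leq R_{j+1}(t_{j+1}) - R_j(t_j) + C_1 \int_{t_j}^{t_{j+1}} m \, dt + \frac{2C_1}{\lambda \Lambda j}.
\]
When this is summed over $j$, the first three terms on the right have bounded partial sums. The series $\sum_j \int_{t_j}^{t_j'} m$ converges, while $\sum_j 1/j$ diverges. Hence there are infinitely many $j$ such that
\begin{equation}\label{goodj}
Z_j(t_j') - Z_j(t_j) + \frac1\varepsilon \int_{t_j}^{t_j'} m \, dt \leq \frac{3C_1}{\lambda \Lambda j} = \frac{3C_1}{\lambda} \frac{s_j}{r_j}.
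\end{equation}
From now on, $j$ tends to infinity along this sequence, and we write $s = s_j$, $r = r_j$.

Apply the weak type maximal inequality to the measure $\mu := dZ_j + \varepsilon^{-1} m \, dt$ on $[t_j,t_j']$. By \eqref{goodj}, there is an admissible time $t_* \in (-3s/5,-s/2)$ such that
\[
\mu([t_* - t, t_* + t]) \leq C t/r, \quad 0 < t \leq s/4.
\]
We pass to scale $r$ and move the origin of time to $t_*$. Set
\[
L := R_j(t_*)/r, \quad \tau := s/(8r^2).
\]
Then $rL \to 1$ and $\tau \to \infty$. For an absolute constant $C_2 \geq 1$, we have
\begin{equation}\label{good}
|Y(t) - L| \leq C_2 |t|, \qquad \int_{-|t|}^{|t|} m \, dt' \leq C_2 \varepsilon |t|.
\end{equation}
The first inequality holds for almost every $|t| \leq 2\tau$, and the second for every $|t| \leq 2\tau$.

3. \textit{Regularity in a cone}. We claim that there is an absolute constant $C_0$ such that \eqref{conehyp1} holds in the region
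\[
|t| < \tau, \quad \rho := L - |x| > C_0(1+|t|),
\]
and that $\p_t \omega$ and $\nabla^2 \omega$ are locally bounded there.

Let $c \leq 1/8$ be a small absolute constant with $c^2 \leq 1/(4C_2)$, and let $C_0 \geq c^{-2}$. For $(x,t)$ in this region, set
\[
\varrho := c \min(\rho,\tau)^{1/2}, \quad \ell := \rho/8.
\]
Then $1 \leq \varrho \leq \ell$. If $t' \in (t-\varrho^2,t)$, then $|t'| \leq \min(2\tau,\rho)$ and $C_2|t'| \leq \rho/2$. By \eqref{good}, we have $Y(t') \geq |x| + \rho/2$, and so
\begin{equation}\label{Gsmall}
G(t',|x|+\rho/2) \leq \delta
\end{equation}
for almost every such $t'$.

Next we estimate $\theta_\ell * u$ on $B(x,\ell)$. By \eqref{good}, there is a time $t^\circ \in (-1,1)$ with $m(t^\circ) \leq C_2$. At that time, $|\theta_\ell * u| \leq C\rho^{-1/2}$. The equations and \eqref{mdef} give
\[
|\p_t (\theta_\ell * u)| \leq \norm{\Delta \theta_\ell}_{L^{6/5}} m^{1/2} + C\norm{\nabla \theta_\ell}_{L^{3/2}} m \leq C \rho^{-2} (1+m).
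\]
Integrating from $t^\circ$ to $t'$ and using \eqref{good}, we find that $|\theta_\ell * u(\cdot,t')| \leq C\rho^{-1/2}$.

We now apply \eqref{vel2}, with $\rho/2$ in place of $\rho$. By \eqref{Gsmall},
\[
\frac1\varrho \int_{B(x,\varrho)} |u(y,t')|^2 \, dy \leq C \varrho \rho^{-1/2} + C \varrho^2 \rho^{-1} \leq Cc.
\]
Fix $c$ so small that Theorem \ref{chaewolf} applies. Together with Theorem \ref{serrin}, it gives
\[
|\nabla^k u| \leq C \varrho^{-1-k} \quad \text{in } Q((x,t),\varrho/4), \quad 0 \leq k \leq 3.
\]
Since $(\p_t - \Delta)\omega = \omega \cdot \nabla u - u \cdot \nabla \omega$ and $1 \leq \varrho$, the claim follows after increasing $C_0$.

4. \textit{Propagation of smallness}. Let $K,\kappa,\rho_0$ be given by Proposition \ref{cone} for this $C_0$. They are absolute constants. Set
\[
\Lambda := 200 K \log(1/\lambda), \quad h := \frac{\kappa}{1600}, \quad b := \frac{r}{200 s} = \frac{\Lambda j}{200}, \quad H := \frac hr.
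\]
Since $L \leq 2/r \leq \lambda^{-j}$, we have $b \geq K \log L$. Also $H = \kappa b \tau$, and for large $j$ we have $H \leq \kappa L$ and $b^2 \leq H$. Thus \eqref{param} holds.

By \eqref{Rtoone}, the set $\{ \rho \geq H/2, \ |t| < \tau \}$ corresponds, in the original variables, to a subset of $B(1-h/3) \times (-s,0)$. Apply Proposition \ref{ball} with $R = 1-h/6$. On this subset, $R^2 - |x|^2 \geq h/4$, so the weight in \eqref{balleq} is at least $e^{h/(16s)}$. Returning to scale $r$, we obtain
\begin{equation}\label{deep}
\int_{-\tau}^\tau \int_{\rho \geq H/2} |\omega|^2 + |\nabla \omega|^2 \, dx \, dt \leq \frac{C(u)}{r} e^{-h/(16s)} \leq e^{-3h/(100s)} = e^{-6bH}.
\end{equation}
This proves \eqref{conehyp2}. Hence \eqref{coneconcl} holds.

5. \textit{Contradiction}. Let $L' := L + 2C_2$. For almost every $|t| < 1$, we have $Y(t) < L' \leq 2/r$ by \eqref{good}. The definition \eqref{frontdef} of the front then implies $\cG(t,L') > \delta$.

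On the other hand, we estimate $\Omega(t,L')$ by splitting space into three regions. Where $\rho \leq \rho_0$, the weight is bounded by an absolute constant, and we use \eqref{good}. Where $\rho > \rho_0$, the weight is at most $CL^{1/2}$, and we use \eqref{coneconcl} for $\rho < H/2$ and \eqref{deep} for $\rho \geq H/2$. By \eqref{compare},
\[
2\delta \leq \int_{-1}^1 \cG(t,L') \, dt \leq C \varepsilon + C L^{1/2} \big( L^{-1} + e^{-6bH} \big) + 2 \sup \cE = C\varepsilon + o(1)
\]
as $j \to \infty$. Choosing $\varepsilon$ with $C\varepsilon < \delta$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{epsreg}]
Otherwise, there are solutions $(u_n,P_n)$ satisfying the bound with $M$ such that
\[
\norm{\omega_n(\cdot,0)}_{H^{-2}(B(1/2))} \leq 1/n, \quad \norm{u_n}_{L^\infty(Q(1/n))} \geq n.
\]
By Proposition \ref{compact}, a subsequence converges to a suitable weak solution $u$ in $Q(3/4)$ that is singular at the origin. The equations bound $\p_t u_n$ in $L^{3/2}_t W^{-2,3/2}_x$. Hence the pairings of $u_n(\cdot,t)$ with a fixed test function are equicontinuous on $[-1,0]$, and $u_n(\cdot,0) \to u(\cdot,0)$ in the sense of distributions. Thus $\omega(\cdot,0) = 0$ in $B(1/2)$, which contradicts Theorem \ref{trace}.
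\end{proof}

\begin{proof}[Proof of Corollary \ref{BU}]
Suppose that $\omega(\cdot,t_0) \equiv 0$ for some $t_0 \in (-T,0]$. Apply Theorem \ref{epsreg} in the cylinders $Q((z,t_0),r)$, where $r := \min(1,\sqrt{T+t_0})$. The constants are uniform in $z$, so $u$ is bounded in a strip $\R^3 \times (t_1,t_0)$. By Theorem \ref{serrin}, its spatial derivatives are bounded in a smaller strip. Theorem \ref{halfspace}, applied in half spaces, shows that $\omega \equiv 0$ in that strip. The set of times at which $\omega \equiv 0$ is closed, by weak continuity. It must therefore contain $(-T,0]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{profile}]
Let $u_n(x,t) := r_n u(x_0 + r_n x, T^* + r_n^2 t)$, with pressure $P_n$. In either case, Proposition \ref{energy} shows that \eqref{energyeq} holds for $u_n$, uniformly for large $n$. By interpolation and \eqref{pressure1}, after subtracting a function of time from $P_n$,
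\[
\sup_n \Big( \norm{u_n(\cdot,0)}_{L^2(B(1))} + \iint_{Q(1/2)} |u_n|^3 + |P_n|^{3/2} \Big) < \infty.
\]
Suppose that $u_n(\cdot,0) \to 0$ in the sense of distributions. By Rellich's theorem, $\omega_n(\cdot,0) \to 0$ in $H^{-2}(B(1))$. Theorem \ref{epsreg}, rescaled to $Q(1/2)$, then shows that $u_n$ is regular at the origin for large $n$. This contradicts the assumption that $(x_0,T^*)$ is singular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{mild}, there is a singular point $(x_0,T^*)$. If \eqref{meancrit} fails, then hypothesis (a) of Theorem \ref{profile} holds along some sequence $r_n \dto 0$. If \eqref{limcrit} fails, then hypothesis (b) holds along some sequence.

In both cases, $u(\cdot,t_n)$ is bounded in $\dot B^{-1}_{\infty,q}$ along some sequence $t_n \upto T^*$; in the second case we use \eqref{chain2}. Let $f := u(\cdot,T^*)$, which is the limit of $u(\cdot,t_n)$ as a tempered distribution. By lower semicontinuity,
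\[
c_j := 2^{-j} \norm{\dot \Delta_j f}_{L^\infty} \in \ell^q(\Z), \qquad \norm{\dot S_j f}_{L^\infty} \leq C 2^j.
\]
Hence $f = \sum_j \dot \Delta_j f$. Since $q < \infty$, we have $c_j \to 0$ as $j \to \infty$. By \eqref{testfn}, $r f(x_0 + r\cdot) \to 0$ in the sense of distributions as $r \dto 0$. This contradicts Theorem \ref{profile}.
\end{proof}

\section{Appendix}\label{sec:appendix}

\subsection{Function spaces and mild solutions}

We write $\dot \Delta_j$ and $\dot S_j$ for the homogeneous Littlewood-Paley blocks and low-frequency cutoffs, and $\tilde \Delta_j := \dot \Delta_{j-1} + \dot \Delta_j + \dot \Delta_{j+1}$. The Riesz transforms are $R_i$, and $\bP$ is the Leray projector. We set $\norm{f}_{L^2_{\rm uloc}} := \sup_z \norm{f}_{L^2(B(z,1))}$. For $1 \leq l \leq p < \infty$, the Morrey and Besov-Morrey norms \cite{KozonoYamazaki} are
\begin{gather*}
\norm{f}_{\cM^p_l} := \sup_{z, R} R^{3/p - 3/l} \norm{f}_{L^l(B(z,R))}, \\
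\norm{f}_{\dot \cN^s_{p,l,q}} := \big\lVert 2^{js} \norm{\dot \Delta_j f}_{\cM^p_l} \big\rVert_{\ell^q(\Z)}.
\end{gather*}
Replacing $\cM^p_l$ by $L^p$, $p \leq \infty$, gives the norm of $\dot B^s_{p,q}$. Elements of these spaces are required to satisfy $f = \sum_j \dot \Delta_j f$. The last embedding in \eqref{chain2} follows from Bernstein's inequality $\norm{\dot \Delta_j f}_{L^\infty} \leq C 2^{3j/p} \norm{\dot \Delta_j f}_{\cM^p_l}$.

If $f = \sum_j \dot \Delta_j f$ and $c_j := 2^{-j}\norm{\dot \Delta_j f}_{L^\infty}$, then every test function $\varphi$ satisfies
\begin{equation}\label{testfn}
|\la r f(x_0 + r \cdot), \varphi \ra| \leq C \norm{\varphi}_{W^{2,1}} \sum_{j \in \Z} c_j \min\big( 2^j r, (2^j r)^{-1} \big).
\end{equation}
To see this, move $\tilde \Delta_j$ onto the rescaled test function, and use two derivatives of $\varphi$ when $2^j r > 1$.

\begin{thm}[Mild solutions {\cite[Theorems 2.6 and 4.2, Corollary 4.6]{Albritton}}]\label{mild}
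Let $3 < p_0,q_0 < \infty$, and let $u_0 \in \dot B^{s_{p_0}}_{p_0,q_0}$ be divergence free. There is a unique maximal mild solution $u \in C((0,T^*);L^{p_0} \cap L^\infty)$ in the class specified in \cite{Albritton}, with pressure $P = R_iR_j(u_iu_j)$. Suppose that $T^* < \infty$. Then $(u,P)$ is a suitable weak solution in every cylinder $Q((x,T^*),r)$ with $r^2 < T^*$. Moreover, $u(\cdot,t)$ converges as a tempered distribution when $t \upto T^*$, and $u$ has a singular point at time $T^*$.
\end{thm}

By the usual smoothing of bounded mild solutions, all derivatives of $u$ are bounded on compact subintervals of $(0,T^*)$.

\subsection{Pressure estimates}

\begin{lem}\label{pressure}
Let $F \in L^{p_0}(\R^3)$ for some $1<p_0<\infty$, and let $P := R_iR_jF_{ij}$. Recall that $\phi(x) = (1+|x|^2)^{-2}$. For $1 < s < \infty$ and $z \in \R^3$,
\begin{gather}
\inf_c \norm{P - c}_{L^s(B(z,2))} \leq C(s) \Big( \norm{F}_{L^s(B(z,3))} + \int \phi(y-z) |F(y)| \, dy \Big), \label{pressure1} \\
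\inf_c \norm{P - c}_{L^2(\phi \, dx)} \leq C \norm{F}_{L^2(\phi \, dx)}. \label{pressure2}
\end{gather}
\end{lem}

\begin{proof}
The first estimate follows from the Calder{\'o}n-Zygmund theorem, since the gradient of the kernel is $O(|y|^{-4})$.

For the second, let $A_0 := B(2)$ and $A_k := B(2^{k+1}) \setminus B(2^k)$ for $k \geq 1$. Let $P_k$ be the pressure associated with $F \mathbf 1_{A_k}$. Set $c_0 := 0$ and $c_k := P_k(0)$ for $k \geq 1$, so that $|c_k| \leq C 2^{-3k/2} \norm{F}_{L^2(A_k)}$. The gradient bound on the kernel and the $L^2$ boundedness of $R_iR_j$ give, respectively,
\[
\norm{P_k - c_k}_{L^2(A_n)} \leq C \norm{F}_{L^2(A_k)} \times
\begin{cases} 2^{5(n-k)/2}, & n \leq k-2, \\ 2^{3(n-k)/2}, & n \geq k-1. \end{cases}
\]
In both cases,
\[
2^{-2n} \norm{P_k - c_k}_{L^2(A_n)} \leq C 2^{-|n-k|/2} \, 2^{-2k} \norm{F}_{L^2(A_k)}.
\]
Now sum in $k$ and apply Young's inequality on $\ell^2$.
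\end{proof}

\subsection{Suitable weak solutions and $\varepsilon$-regularity}

We write $B(x,r)$ for a ball and $Q((x,t),r) := B(x,r) \times (t-r^2,t)$ for a parabolic cylinder. The center is omitted when it is the origin. A pair $(u,P)$ is a \emph{suitable weak solution} in a cylinder if
\[
u \in L^\infty_t L^2_x \cap L^2_t H^1_x, \quad P \in L^{3/2},
\]
the equations hold in the sense of distributions, and
\[
(\p_t - \Delta)|u|^2 + 2|\nabla u|^2 + \div \big( (|u|^2 + 2P) u \big) \leq 0.
\]
We always take the representative that is weakly continuous in $L^2$ up to the final time. A point $z$ is \emph{regular} if $u \in L^\infty(Q(z,r))$ for some $r>0$, and \emph{singular} otherwise.

\begin{thm}[\cite{CKN,Lin,ESS}]\label{ckn}
There is an absolute constant $\varepsilon_0 > 0$ such that a suitable weak solution with $r^{-2} \iint_{Q(z,r)} |u|^3 + |P|^{3/2} \leq \varepsilon_0$ is bounded in $Q(z,r/2)$.
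\end{thm}

In particular, the singular points at a fixed time cannot fill a ball. Such a ball would contain about $r^{-3}$ disjoint balls of radius $r$, each contributing $\varepsilon_0 r^2$ to a finite integral.

\begin{thm}[Criterion without pressure \cite{ChaeWolf}]\label{chaewolf}
There are absolute constants $\varepsilon_1, C > 0$ such that the following holds. If $(u,P)$ is a suitable weak solution in $Q((x,t),r)$ and
\[
\operatorname*{ess\,sup}_{t-r^2 < t' < t} \frac1r \int_{B(x,r)} |u(y,t')|^2 \, dy \leq \varepsilon_1,
\]
then $|u| \leq C/r$ in $Q((x,t),r/2)$.
\end{thm}

This is the case $q=2$ of Theorem 2.5 in \cite{ChaeWolf}, whose proof takes place in the given cylinder. It is proved there for the local suitable weak solutions of \cite{Wolf}. That class includes all suitable weak solutions; see \cite[Theorem 1.3]{Kwon}.

\begin{thm}[Interior regularity \cite{Serrin}]\label{serrin}
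If a suitable weak solution satisfies $|u| \leq A/r$ in $Q(z,r)$, then $|\nabla^k u| \leq C(k,A) r^{-1-k}$ in $Q(z,r/2)$ for every $k \geq 0$.
\end{thm}

The constants do not involve the pressure. Indeed, interior estimates for the equation $(\p_t - \Delta) \omega = -\curl \div (u \otimes u)$ bound $\omega$ in every $L^s$, $s < \infty$, in terms of $A$. One then bootstraps, using $-\Delta u = \curl \omega$.

\begin{prop}[Compactness and persistence of singularities]\label{compact}
Let $(u_n,P_n)$ be suitable weak solutions in $Q(1)$ that are bounded in $L^3 \times L^{3/2}$. Along a subsequence, for every $R<1$, we have $u_n \to u$ in $L^3(Q(R))$ and $P_n \rightharpoonup P$ in $L^{3/2}(Q(R))$, where $(u,P)$ is a suitable weak solution in $Q(R)$. If $\norm{u_n}_{L^\infty(Q(R))} \to \infty$ for every $0<R<1$, then $u$ is singular at the origin.
\end{prop}

This is due to Lin \cite{Lin} and Rusin and {\v S}ver{\'a}k \cite{RusinSverak}. The form above is Lemma 2.2 and Proposition 2.3 of \cite{ABTypeI}. The last result is needed only for Corollary \ref{BU}.

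\begin{thm}[Backward uniqueness \cite{ESS}]\label{halfspace}
Suppose that $f, \nabla f, \nabla^2 f, \p_t f$ are bounded in $\R^3_+ \times (-T,0)$ and that $|(\p_t - \Delta) f| \leq C(|f| + |\nabla f|)$ there. If $f(\cdot,0) = 0$, then $f \equiv 0$.
\end{thm}

\end{document}
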